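\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\en}{W}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Scal}{Scal}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Sharp Sobolev and Willmore inequalities]{A note on the sharp Sobolev and Willmore inequalities for submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $L^2$ Sobolev inequality of Michael and Simon with optimal constants. On every submanifold of Euclidean space of dimension $n\geq 3$ and arbitrary codimension,
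$$
\int \Big(|\nabla\varphi|^2+\frac{n(n-2)}4|H|^2\varphi^2\Big)d\mu\ \geq\ \frac{n(n-2)}4\,|\mathbb S^n|^{\frac2n}\Big(\int|\varphi|^{\frac{2n}{n-2}}d\mu\Big)^{\frac{n-2}n},
$$
where $H$ is the averaged mean curvature vector. The constant on the right is the Euclidean constant of Aubin and Talenti, and the coefficient of $|H|^2$ cannot be lowered. We also prove a sharp Gagliardo--Nirenberg inequality and a sharp eigenvalue bound, both of which include the case of surfaces.

As a consequence, round spheres are the only minimizers of the Willmore energy $\int|H|^2d\mu$ among closed submanifolds of given area, in every dimension $n\ge2$ and every codimension. For hypersurfaces the same holds for $\int|H|^pd\mu$ whenever $p\geq p_n$, where $p_n\to1$ as $n\to\infty$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:Int}

The membrane energy of Helfrich \cite{Helfrich} with zero spontaneous curvature and without its volume term is
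\begin{equation}\label{eq:Energy}
\en_\lambda(f):=\en(f)+\lambda\mu(f),\qquad \en(f):=\int_\Sigma|H|^2d\mu .
\end{equation}
We consider it for smooth immersions $f:\Sigma\to\R^N$ of a manifold $\Sigma$ without boundary of dimension $n$, where $2\leq n<N$. Here $d\mu$ is the induced measure, $\mu(f)$ its total mass, $A$ the second fundamental form, and $H=\frac1n\tr A$ the mean curvature vector. Thus $|H|=1$ on the unit sphere $\mathbb S^n$, whose area we denote by $\omega_n$. We call $\Sigma$ \emph{closed} if it is compact and connected. We call $f$ a \emph{round sphere} if it is a diffeomorphism onto a sphere in an affine subspace of dimension $n+1$.

Two inequalities carry much of the analysis of \eqref{eq:Energy}. The first is Willmore's inequality \cite{Willmore}
\begin{equation}\label{eq:Willmore2}
\en(f)\geq4\pi
\end{equation}
for closed surfaces. Blatt \cite{Blatt} combined it with the behavior of $\en_\lambda$ under dilations to bound the lifespan of the gradient flow of $\en_\lambda$. For $n\geq3$ the energy $\en$ is no longer scale invariant, and the counterpart of \eqref{eq:Willmore2} is the assertion
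\begin{equation}\label{eq:Willmore}
\en(f)\geq\omega_n^{\frac2n}\,\mu(f)^{\frac{n-2}n}
\end{equation}
that spheres have the least energy for their area. As far as we know, \eqref{eq:Willmore} has been established for $n\geq 3$ only under additional hypotheses on $f$ or with a smaller constant.

The second is the Sobolev inequality of Allard \cite{Allard} and Michael and Simon \cite{MichaelSimon}. It is the basis of the integral estimates for these flows in \cite{KuwertSchaetzle,McCoyWheeler}. For $n\geq3$ it bounds the $L^{2n/(n-2)}$-norm of a function $\varphi$ by the $L^2$-norms of $\nabla\varphi$ and $|H|\varphi$.

Our main result gives the best constants in this bound. It contains both \eqref{eq:Willmore} and the sharp Sobolev inequality on $\R^n$.

\begin{theorem}\label{thm:Sobolev}
Let $n\geq3$ and let $f:\Sigma\to\R^N$ be any immersion. Then every $\varphi\in C_c^\infty(\Sigma)$ satisfies
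\begin{equation}\label{eq:Sobolev}
\int_\Sigma\Big(|\nabla\varphi|^2+\frac{n(n-2)}4|H|^2\varphi^2\Big)d\mu\geq\frac{n(n-2)}4\,\omega_n^{\frac2n}\Big(\int_\Sigma|\varphi|^{\frac{2n}{n-2}}d\mu\Big)^{\frac{n-2}n}.
\end{equation}
If $\Sigma$ is closed and equality holds for some $\varphi>0$, then $f$ is a round sphere.
\end{theorem}

No completeness, embeddedness or convexity is assumed. The constant on the right is the one found by Aubin \cite{Aubin} and Talenti \cite{Talenti} for $\R^n$. In particular, every minimal submanifold, of any codimension, satisfies the $L^2$ Sobolev inequality with the Euclidean constant. Constant functions on round spheres give equality, so the coefficient of $|H|^2$ is optimal as well.

The same method yields two further sharp inequalities, which include the case of surfaces.

\begin{theorem}\label{thm:GN}
Let $n\geq2$ and let $f:\Sigma\to\R^N$ be any immersion.
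\begin{enumerate}
\item[(i)] Every $\varphi\in C_c^\infty(\Sigma)$ satisfies
\begin{multline}\label{eq:GN}
\int_\Sigma\Big(|\nabla\varphi|^2+\frac{(n-1)^2}4|H|^2\varphi^2\Big)d\mu\cdot\Big(\int_\Sigma|\varphi|^{\frac{2n}{n-1}}d\mu\Big)^{\frac2n}\\
\geq\frac{(n-1)^2}4\,\omega_n^{\frac2n}\int_\Sigma|\varphi|^{\frac{2(n+1)}{n-1}}d\mu .
\end{multline}
If $\Sigma$ is closed and equality holds for some $\varphi>0$, then $f$ is a round sphere.
\item[(ii)] If $\Sigma$ is closed, the lowest eigenvalue $\Lambda$ of $-\Delta+\frac{n^2}4|H|^2$ satisfies
\begin{equation}\label{eq:Eigen}
\Lambda\geq\frac{n^2}4\Big(\frac{\omega_n}{\mu(f)}\Big)^{\frac2n},
\end{equation}
with equality if and only if $f$ is a round sphere.
\end{enumerate}
\end{theorem}

For surfaces, \eqref{eq:GN} reads
$$
\int_\Sigma\Big(|\nabla\varphi|^2+\frac14|H|^2\varphi^2\Big)d\mu\cdot\int_\Sigma\varphi^4d\mu\geq\pi\int_\Sigma\varphi^6d\mu .
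$$
For $\varphi=1$ this is \eqref{eq:Willmore2}. In the plane it is one of the sharp inequalities of Del Pino and Dolbeault \cite{DelPinoDolbeault}.

For hypersurfaces we can lower the exponent in \eqref{eq:Willmore}. We set
\begin{equation}\label{eq:pn}
p_n:=\frac{2n^2-2}{2n^2+n}\,(2n+2)^{\frac1{n-1}}=1+\frac{\log n}n+O\Big(\frac1n\Big).
\end{equation}
One has $p_n<2$ for $n\geq4$. For example, $p_4<1.8$, $p_{10}<1.34$ and $p_{100}<1.06$.

\begin{theorem}\label{thm:Willmore}
Let $\Sigma$ be closed and let $f:\Sigma\to\R^N$ be an immersion. Assume that either
\begin{enumerate}
\item[(i)] $n\geq2$ and $p\geq2$, or
\item[(ii)] $n\geq3$, $N=n+1$ and $p\geq p_n$.
\end{enumerate}
Then
\begin{equation}\label{eq:Lp}
\int_\Sigma|H|^pd\mu\geq\omega_n^{\frac pn}\,\mu(f)^{\frac{n-p}n},
\end{equation}
with equality if and only if $f$ is a round sphere.
\end{theorem}

Inequality \eqref{eq:Lp} is false for $p<1$. The case $p=1$ would be Minkowski's inequality without convexity, and we do not reach it.

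The article is organized as follows. Section~\ref{sec:Rev} collects the closest earlier results and says which ideas we take from them. Section~\ref{sec:Con} proves two integral inequalities that hold for every $C^2$ function on a closed submanifold. In Section~\ref{sec:Fun} we apply them to solutions of linear equations and obtain Theorems~\ref{thm:Sobolev} and~\ref{thm:GN}. Section~\ref{sec:Ene} contains the proof of Theorem~\ref{thm:Willmore} and consequences for space forms, Yamabe constants and geometric flows.

\section{Review of the results of Brendle and related work}\label{sec:Rev}

Brendle determined the sharp constant in two forms of the Michael--Simon inequality. We state his results in our normalization of $H$, and write $B^n$ for the unit ball in $\R^n$.

\begin{theorem}[\cite{Brendle2021}]\label{thm:Brendle1}
Let $\Sigma\subset\R^{n+2}$ be a compact $n$-dimensional submanifold, possibly with boundary, and let $\varphi>0$ be smooth. Then
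$$
\int_\Sigma\sqrt{|\nabla\varphi|^2+n^2|H|^2\varphi^2}+\int_{\partial\Sigma}\varphi\geq n|B^n|^{\frac1n}\Big(\int_\Sigma\varphi^{\frac n{n-1}}\Big)^{\frac{n-1}n}.
$$
\end{theorem}

\begin{theorem}[\cite{Brendle2022}]\label{thm:Brendle2}
Let $\Sigma\subset\R^N$ be a closed $n$-dimensional submanifold and let $\varphi>0$ be smooth with $\int_\Sigma\varphi=1$. Then
$$
\int_\Sigma\varphi\Big(\log\varphi+n+\frac n2\log4\pi\Big)\leq\int_\Sigma\frac{|\nabla\varphi|^2}\varphi+n^2\int_\Sigma|H|^2\varphi .
$$
\end{theorem}

By symmetrization, Theorem~\ref{thm:Brendle1} gives the Euclidean Sobolev constant on minimal submanifolds of codimension at most two. For minimal submanifolds of higher codimension, Balogh, Krist\'aly and Mester \cite{BKM} used optimal transport to obtain a constant that is independent of the codimension and asymptotically sharp as $n\to\infty$.

Both of Brendle's inequalities are calibrated on flat space, and both are strict on spheres. For constant $\varphi$, and after optimizing the scale, they give \eqref{eq:Willmore} with $\omega_n^{2/n}$ replaced by the smaller numbers $|B^n|^{2/n}$ and $2\pi e/n$.

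For $p\geq n$, inequality \eqref{eq:Lp} is the classical theorem of Fenchel, Willmore and Chen \cite{Chen}. For $p<n$ the results known to us come from the case $p=1$. This case holds for convex hypersurfaces, for star-shaped mean convex ones by Guan and Li \cite{GuanLi}, and for outward minimizing ones by a theorem of Huisken; see \cite{AFM}. Motivated by Helfrich's energy, Dalphin, Henrot, Masnou and Takahashi \cite{DHMT} asked whether it holds for all closed surfaces in $\R^3$. For embedded surfaces this was proved very recently in \cite{FogagnoloMazzieri,LiLi,MeanWidth}. In higher dimensions, Li and Li \cite{LiLi2} treat $(n-1)$-convex hypersurfaces. The analogue of \eqref{eq:Eigen} for closed curves is due to Exner, Harrell and Loss \cite{EHL}.

We use the Alexandrov--Bakelman--Pucci method. It was applied to the isoperimetric inequality by Cabr\'e \cite{Cabre} and carried over to the normal bundle of a submanifold by Brendle. Lemma~\ref{lem:Contact} below is Brendle's argument, and the use of a weighted linear equation in Section~\ref{sec:Fun} follows him as well. Weights of the form $(1+|\xi|^2)^{-a}$ appear in the transport proof of the Euclidean inequalities by Cordero-Erausquin, Nazaret and Villani \cite{CNV}, and on submanifolds in \cite{BKM}.

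What is new is that for two particular exponents $a$ the integral over the normal space can be evaluated exactly, whatever the size of $H$ and the codimension (Lemma~\ref{lem:Integrals}). Together with the algebraic identity \eqref{eq:Identity}, this makes the method sharp on planes and on spheres at the same time.

\section{Two basic inequalities -- an approach based on contact sets}\label{sec:Con}

Throughout this section $\Sigma$ is closed and $k:=N-n$. We identify $T_x\Sigma$ with a subspace of $\R^N$ and denote its orthogonal complement by $N_x\Sigma$. Note that $H$ does not vanish identically, since $|f|^2$ attains a maximum. For $u\in C^2(\Sigma)$ we abbreviate
$$
z:=\frac{\Delta u}n,\qquad q:=1+|\nabla u|^2 .
$$

\begin{lemma}[cf.\ \cite{Brendle2021,Brendle2022}]\label{lem:Contact}
Let $u\in C^2(\Sigma)$ and let $\rho:[0,\infty)\to[0,\infty)$ be a Borel function. Then
\begin{equation}\label{eq:Contact}
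\int_{\R^N}\rho(|\xi|^2)\,d\xi\leq\int_\Sigma\int_{N_x\Sigma}\big(z-\langle H,y\rangle\big)_+^n\,\rho\big(|\nabla u|^2+|y|^2\big)\,dy\,d\mu(x).
\end{equation}
If $\rho>0$ and both sides are finite and equal, then $f$ is a round sphere.
\end{lemma}

\begin{proof}
On the normal bundle we define the $C^1$ map $\Phi$ and the symmetric form $B$ by
$$
\Phi(x,y):=\nabla u(x)+y\in\R^N,\qquad B(x,y):=\nabla^2u(x)-\langle A(x),y\rangle .
$$
With respect to the splitting $\R^N=T_x\Sigma\oplus N_x\Sigma$, the differential of $\Phi$ is block triangular with diagonal blocks $B$ and the identity. Hence the Jacobian of $\Phi$ is $|\det B|$.

Given $\xi\in\R^N$, let $x$ be a minimum point of $u-\langle\xi,f\rangle$ and let $y$ be the normal component of $\xi$ at $x$. The first and second order conditions at $x$ say that $\Phi(x,y)=\xi$ and $B(x,y)\geq0$. So $\Phi$ maps the set $\{B\geq0\}$ onto $\R^N$, and the area formula gives
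$$
\int_{\R^N}\rho(|\xi|^2)\,d\xi\leq\int_{\{B\geq0\}}\rho(|\Phi|^2)\det B\,dy\,d\mu .
$$
On $\{B\geq0\}$ we have $\det B\leq(\frac1n\tr B)^n$. Since $\frac1n\tr B=z-\langle H,y\rangle$, this proves \eqref{eq:Contact}.

Now assume equality, with $\rho>0$ and finite integrals. At almost every point of the open set $U:=\{\tr B>0\}$ we must have $B\geq0$ and $\det B=(\frac1n\tr B)^n$. By continuity, the trace-free part of $B$ vanishes on all of $U$. If $H(x)\neq0$, then $U\cap N_x\Sigma$ is an open half-space. Since $B$ is affine in $y$, the trace-free part $A^0$ of $A$ vanishes at $x$.

As $n\geq2$, the Codazzi equations show that $|H|$ is locally constant on $\{H\neq0\}$. Every component of this nonempty open set is therefore closed, so the set is all of $\Sigma$. Thus $f$ is totally umbilic and covers a round $n$-sphere. This sphere is simply connected, so $f$ is a diffeomorphism onto it.
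\end{proof}

For $m>0$ let $\gamma_m$ be the probability measure on $\R$ whose density is proportional to $(1+t^2)^{-m-\frac12}$.

\begin{lemma}\label{lem:Integrals}
For all $\eta\geq0$ we have
\begin{equation}\label{eq:Int1}
\int_\R(1-\eta^2+2\eta t)_+^n\,d\gamma_n(t)=1,
\end{equation}
and, if $n\geq3$,
\begin{equation}\label{eq:Int2}
\int_\R(1-\eta^2+2\eta t)_+^n\,d\gamma_{n-1}(t)=1+\frac n{n-2}\,\eta^2 .
\end{equation}
\end{lemma}

\begin{proof}
We compute
$$
I_m(\eta):=\int_\R(1-\eta^2+2\eta t)_+^n\,(1+t^2)^{-m-\frac12}dt .
$$
The left-hand sides above are the quotients $I_m(\eta)/I_m(0)$ for $m=n$ and $m=n-1$.

Write $\eta=\tan\alpha$ with $\alpha\in[0,\frac\pi2)$, and substitute $t=\tan(\psi+\alpha)$ with $|\psi+\alpha|<\frac\pi2$. Then
$$
1-\eta^2+2\eta t=\frac{\cos(\psi-\alpha)}{\cos^2\alpha\,\cos(\psi+\alpha)},
$$
which is positive exactly for $|\psi|<\frac\pi2-\alpha$. Hence
$$
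I_m(\eta)=\frac1{\cos^{2n}\alpha}\int_{-\frac\pi2+\alpha}^{\frac\pi2-\alpha}\cos^n(\psi-\alpha)\,\cos^{2m-1-n}(\psi+\alpha)\,d\psi .
$$
Only the part of the integrand that is even in $\psi$ contributes. We define $r\in(-1,1)$ by $\sin\psi=r\cos\alpha$, so that
$$
\cos(\psi-\alpha)\cos(\psi+\alpha)=(1-r^2)\cos^2\alpha,\qquad\cos\psi\,d\psi=\cos\alpha\,dr .
$$

For $m=n$ the integrand is $\big((1-r^2)\cos^2\alpha\big)^{n-1}\cos(\psi-\alpha)$. The even part of the last factor is $\cos\alpha\cos\psi$. Therefore $I_n(\eta)=\int_{-1}^1(1-r^2)^{n-1}dr$, which does not depend on $\eta$. This is \eqref{eq:Int1}.

For $m=n-1$ the integrand is $\big((1-r^2)\cos^2\alpha\big)^{n-3}\cos^3(\psi-\alpha)$. The even part of the last factor is
$$
\cos^3\alpha\,\cos\psi\,\big(1-r^2\cos^2\alpha+3r^2\sin^2\alpha\big).
$$
Using $\cos^{-2}\alpha=1+\eta^2$, we find
$$
I_{n-1}(\eta)=\int_{-1}^1(1-r^2)^{n-2}dr+\eta^2\int_{-1}^1(1-r^2)^{n-3}(1+3r^2)\,dr .
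$$
The second integral is $\frac n{n-2}$ times the first, because
$$
n(1-r^2)^{n-2}-(n-2)(1-r^2)^{n-3}(1+3r^2)=2\frac d{dr}\big(r(1-r^2)^{n-2}\big).
$$
This proves \eqref{eq:Int2}.
\end{proof}

To use the lemma, we associate with $u\in C^2(\Sigma)$ the continuous nonnegative function
$$
\sigma:=\frac{z+\sqrt{z^2+q|H|^2}}q .
$$
It vanishes exactly where $H=0$ and $z\leq0$. At all other points it is the unique positive solution of
\begin{equation}\label{eq:Sigma}
2z=q\sigma-\frac{|H|^2}\sigma .
\end{equation}

\begin{theorem}\label{thm:Basic}
For every $u\in C^2(\Sigma)$ we have
\begin{equation}\label{eq:Basic1}
\int_\Sigma\sigma^nd\mu\geq\omega_n,
\end{equation}
and, if $n\geq3$,
\begin{equation}\label{eq:Basic2}
\int_\Sigma\big((n-2)\,q\,\sigma^n+n|H|^2\sigma^{n-2}\big)d\mu\geq2(n-1)\,\omega_n .
\end{equation}
Equality in either of these implies that $f$ is a round sphere.
\end{theorem}

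\begin{proof}
Let $m=n$, or let $m=n-1$ and $n\geq3$. We apply Lemma~\ref{lem:Contact} with $\rho(s)=(1+s)^{-m-\frac k2}$, and put
$$
C:=\int_{\R^k}(1+|y|^2)^{-m-\frac k2}dy .
$$
Splitting $\R^N=\R^n\times\R^k$ and rescaling the second variable, we see that the left-hand side of \eqref{eq:Contact} equals $C\int_{\R^n}(1+|v|^2)^{-m}dv$.

In the inner integral on the right we choose coordinates with $-H=|H|e_1$ and replace $y$ by $\sqrt q\,y$. Integrating out $y_2,\dots,y_k$ gives
\begin{align*}
\int_{N_x\Sigma}\frac{(z-\langle H,y\rangle)_+^n}{(q+|y|^2)^{m+\frac k2}}\,dy
&=q^{-m}\int_{\R^k}\frac{(z+\sqrt q\,|H|\,y_1)_+^n}{(1+|y|^2)^{m+\frac k2}}\,dy\\
&=C\,q^{-m}\int_\R\big(z+\sqrt q\,|H|\,t\big)_+^n\,d\gamma_m(t).
\end{align*}
The constant $C$ cancels, and with it the codimension disappears:
\begin{equation}\label{eq:Reduced}
\int_{\R^n}\frac{dv}{(1+|v|^2)^m}\leq\int_\Sigma q^{-m}\int_\R\big(z+\sqrt q\,|H|\,t\big)_+^n\,d\gamma_m(t)\,d\mu .
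\end{equation}

Where $\sigma=0$ the inner integral vanishes. Where $\sigma>0$, equation \eqref{eq:Sigma} shows that
$$
z+\sqrt q\,|H|\,t=\frac{q\sigma}2\big(1-\eta^2+2\eta t\big)\qquad\text{with }\eta=\frac{|H|}{\sqrt q\,\sigma}.
$$
By Lemma~\ref{lem:Integrals}, the integrand on the right of \eqref{eq:Reduced} therefore equals
$$
2^{-n}\sigma^n\quad\text{if }m=n,\qquad 2^{-n}\Big(q\sigma^n+\frac n{n-2}|H|^2\sigma^{n-2}\Big)\quad\text{if }m=n-1 .
$$

The left-hand side of \eqref{eq:Reduced} is $\pi^{n/2}\Gamma(m-\frac n2)/\Gamma(m)$. For $m=n$ it equals $2^{-n}\omega_n$, as one sees by stereographic projection. For $m=n-1$ it is larger by the factor $\frac{2(n-1)}{n-2}$. This proves \eqref{eq:Basic1} and \eqref{eq:Basic2}. Equality in either one is equality in \eqref{eq:Contact}, so the last claim follows from Lemma~\ref{lem:Contact}.
\end{proof}

\section{Sharp functional inequalities}\label{sec:Fun}

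It remains to choose $u$. The eigenvalue bound is the simplest case, because there we can make $\sigma$ constant.

\begin{proof}[Proof of Theorem~\ref{thm:GN}\,(ii)]
Since $H\not\equiv0$, we can write $\Lambda=\frac{n^2}4s^2$ with $s>0$. Let $\varphi>0$ be a first eigenfunction and set $u:=-\frac2{ns}\log\varphi$. Then
$$
\Delta u=-\frac2{ns}\frac{\Delta\varphi}\varphi+\frac{ns}2|\nabla u|^2=\frac n{2s}\big(s^2-|H|^2\big)+\frac{ns}2|\nabla u|^2 .
$$
This says that $2z=qs-|H|^2/s$, so $\sigma\equiv s$. Now \eqref{eq:Basic1} gives $s^n\mu(f)\geq\omega_n$, with equality only for a round sphere. Conversely, on a round sphere of radius $R$ we have $\Lambda=n^2/(4R^2)$, which is equality in \eqref{eq:Eigen}.
\end{proof}

Let us next show that it suffices to prove \eqref{eq:Sobolev} and \eqref{eq:GN} for closed $\Sigma$ and positive $\varphi$. Here it helps that the constants do not depend on $N$.

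Given an arbitrary $\Sigma$ and $\varphi\in C_c^\infty(\Sigma)$, choose $\chi\in C_c^\infty(\Sigma)$ that equals $1$ near the support of $\varphi$, and a regular value $c\in(0,1)$ of $\chi$. Then
$$
\Sigma':=\{(x,t)\in\Sigma\times\R:\ t^2=\chi(x)-c\}
$$
is a compact manifold without boundary, and $f'(x,t):=(f(x),t)$ immerses it into $\R^{N+1}$. We set $\varphi'(x,t):=\varphi(x)$ for $t>0$ and $\varphi'(x,t):=0$ for $t\leq0$. This function is smooth, and near its support $f'$ is a translate of $f$. So $\varphi$ and $\varphi'$ have the same integrals in \eqref{eq:Sobolev} and \eqref{eq:GN}.

Both inequalities pass from the components of $\Sigma'$ to their union. For \eqref{eq:Sobolev} this is the subadditivity of $s\mapsto s^{(n-2)/n}$. For \eqref{eq:GN} we enlarge the second factor to the integral over all of $\Sigma'$ and add. Finally, on a closed manifold we may replace $\varphi$ by $\sqrt{\varphi^2+\varepsilon^2}$ and let $\varepsilon\to0$, since this does not increase $|\nabla\varphi|$.

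From now on $\Sigma$ is closed. For a smooth function $w>0$ we write
$$
X:=-\frac{\nabla w}{w^2},\qquad h:=\frac{|H|}w .
$$
We use that an equation $\dv(a\nabla u)=g$ with smooth $a>0$ and smooth $g$ has a smooth solution if $\int_\Sigma g\,d\mu=0$. The equations below are modeled on $\R^n$ with $w=2/(1+|x|^2)$, where they are solved by $u=|x|^2/2$.

\begin{proof}[Proof of Theorem~\ref{thm:GN}\,(i)]
Let $\varphi>0$ and $w:=\varphi^{2/(n-1)}$. Then \eqref{eq:GN} is equivalent to
\begin{equation}\label{eq:GNw}
\int_\Sigma w^{n+1}\big(|X|^2+h^2\big)d\mu\cdot\Big(\int_\Sigma w^nd\mu\Big)^{\frac2n}\geq\omega_n^{\frac2n}\int_\Sigma w^{n+1}d\mu .
\end{equation}
The first integral is positive and homogeneous of degree $n-1$ in $w$. So \eqref{eq:GNw} is unchanged when we multiply $w$ by a constant, and we may assume that
$$
\int_\Sigma w^{n+1}\big(|X|^2+h^2\big)d\mu=\int_\Sigma w^{n+1}d\mu .
$$
We then have to show that $\int_\Sigma w^nd\mu\geq\omega_n$.

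By our normalization there is a solution of
$$
\dv(w^n\nabla u)=\frac n2\,w^{n+1}\big(1-|X|^2-h^2\big).
$$
Expanding the left-hand side and dividing by $\frac n2w^n$, we get
$$
2z=w\big(1-|X|^2+2\langle X,\nabla u\rangle-h^2\big)=qw-\frac{|H|^2}w-w\,|X-\nabla u|^2 .
$$
The function $s\mapsto qs-|H|^2/s$ is strictly increasing on $(0,\infty)$, so \eqref{eq:Sigma} implies $\sigma\leq w$. Hence \eqref{eq:Basic1} gives $\int_\Sigma w^nd\mu\geq\omega_n$. Equality forces equality in \eqref{eq:Basic1}, and then $f$ is a round sphere.
\end{proof}

For the Sobolev inequality we do not compare $\sigma$ with $w$. Instead, we bound the whole integrand in \eqref{eq:Basic2}.

\begin{proof}[Proof of Theorem~\ref{thm:Sobolev}]
Let $\varphi>0$ and $w:=\varphi^{2/(n-2)}$. We set
$$
V:=\int_\Sigma w^nd\mu,\qquad E:=\int_\Sigma w^n\big((n-2)|X|^2+nh^2\big)d\mu .
$$
Since $|\nabla\varphi|^2=\frac{(n-2)^2}4w^n|X|^2$ and $|H|^2\varphi^2=w^nh^2$, the left-hand side of \eqref{eq:Sobolev} is $\frac{n-2}4E$. So we have to prove
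$$
E\geq n\,\omega_n^{\frac2n}V^{\frac{n-2}n}.
$$
Both sides are homogeneous of degree $n-2$ in $w$, and $E>0$. We may thus assume that $E=nV$, and the claim becomes $V\geq\omega_n$.

As $E=nV$, there is a solution of
$$
\dv(w^{n-1}\nabla u)=\frac12\,w^n\big(n-(n-2)|X|^2-nh^2\big).
$$
With $v:=\nabla u$, this equation reads
\begin{equation}\label{eq:PDE}
\frac{2z}w=1-h^2-\frac{n-2}n|X|^2+\frac{2(n-1)}n\langle X,v\rangle .
\end{equation}
Let $\tau:=\sigma/w$. We claim that the function
$$
R:=(n-2)\big(1+|X|^2\big)+nh^2-\big((n-2)\,q\,\tau^n+nh^2\tau^{n-2}\big)
$$
is nonnegative.

This is clear where $\tau=0$. Where $\tau>0$, equations \eqref{eq:Sigma} and \eqref{eq:PDE} say that
$$
Z:=\big(1+|v|^2\big)\tau-\frac{h^2}\tau-1+h^2+\frac{n-2}n|X|^2-\frac{2(n-1)}n\langle X,v\rangle
$$
vanishes. For $j\geq2$ we put
$$
P_j(\tau):=1+(j-1)\tau^j-j\tau^{j-1},
$$
which is nonnegative by the inequality between the arithmetic and the geometric mean. In the sum $R+n(n-2)\tau^{n-1}Z$, the terms containing none of $h$, $X$, $v$ add up to $(n-2)P_n(\tau)$. The terms containing $h$ add up to $nh^2P_{n-1}(\tau)$. The remaining terms add up to
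$$
(n-2)\Big(\big(1+(n-2)\tau^{n-1}\big)|X|^2-2(n-1)\tau^{n-1}\langle X,v\rangle+(n-1)\tau^n|v|^2\Big).
$$
Completing the square and using $Z=0$, we obtain
\begin{multline}\label{eq:Identity}
R=(n-2)P_n(\tau)+\big((n-2)|X|^2+nh^2\big)P_{n-1}(\tau)\\
+(n-1)(n-2)\,\tau^{n-2}\,|\tau v-X|^2\ \geq\ 0 .
\end{multline}
This proves the claim.

We multiply the inequality $R\geq0$ by $w^n$ and integrate. Together with \eqref{eq:Basic2} this yields
$$
2(n-1)\,\omega_n\leq\int_\Sigma\big((n-2)q\sigma^n+n|H|^2\sigma^{n-2}\big)d\mu\leq(n-2)V+E=2(n-1)V .
$$
Hence $V\geq\omega_n$. If $V=\omega_n$, then equality holds in \eqref{eq:Basic2}, and $f$ is a round sphere.
\end{proof}

\begin{remark}
The constants on the right of \eqref{eq:Sobolev} and \eqref{eq:GN} cannot be increased on any given submanifold. On $\R^n$, the functions $(1+|x|^2)^{-(n-2)/2}$ and $(1+|x|^2)^{-(n-1)/2}$ give equality in \eqref{eq:Sobolev} and \eqref{eq:GN}, respectively. After cutting them off, we can transplant them to smaller and smaller geodesic balls in $\Sigma$, and the curvature terms then become negligible. Constant functions on round spheres give equality in both inequalities. So, with these constants on the right, the coefficients of $|H|^2$ cannot be decreased.
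\end{remark}

\section{Curvature energies and their flows}\label{sec:Ene}

We now turn to the lower bounds for $\int_\Sigma|H|^pd\mu$.

\begin{proof}[Proof of Theorem~\ref{thm:Willmore}]
Round spheres give equality in \eqref{eq:Lp}.

(i) Testing with a constant function shows that $\frac{n^2}4\en(f)/\mu(f)\geq\Lambda$. So \eqref{eq:Eigen} implies \eqref{eq:Lp} for $p=2$, together with the statement on equality. The case $p>2$ follows by H\"older's inequality.

(ii) We set
$$
\beta_0:=(2n+2)^{-\frac1{n-1}},\qquad\beta(t):=\max\{t^{\frac1n},\beta_0\},\qquad c:=\frac{n-1}{np},
$$
and first show that
\begin{equation}\label{eq:Elementary}
t-\beta(t)\leq c\,(t^p-1)\qquad\text{for all }t\geq0 .
\end{equation}
Let $t_0:=\beta_0^n=\beta_0/(2n+2)$. The assumption $p\geq p_n$ is equivalent to $c\leq\beta_0-t_0$, which gives \eqref{eq:Elementary} on $[0,t_0]$.

For $t\geq t_0$ we have to show that $\psi(t):=c(t^p-1)-t+t^{1/n}$ is nonnegative. We know that $\psi(t_0)\geq0$, and we compute $\psi(1)=\psi'(1)=0$ and
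$$
\psi''(t)=\frac{n-1}n\,t^{\frac1n-2}\Big((p-1)\,t^{p-\frac1n}-\frac1n\Big).
$$
Since $n\geq3$,
$$
p\geq\frac{n-1}n\Big(1+\frac{\log(2n+2)}{n-1}\Big)>1+\frac1n .
$$
Hence there is $t_*\in(0,1)$ such that $\psi$ is concave on $(0,t_*]$ and convex on $[t_*,\infty)$. Convexity gives $\psi\geq0$ on $[t_*,\infty)$. If $t_0<t_*$, concavity gives $\psi\geq0$ on $[t_0,t_*]$. This proves \eqref{eq:Elementary}.

Now we scale $f$ so that $\mu(f)=\omega_n$, and assume that $\int_\Sigma|H|^pd\mu\leq\omega_n$. We have to show that $f$ is a round sphere. Writing $\beta$ for $\beta(|H|)$, we get from \eqref{eq:Elementary} that
$$
\kappa:=\frac{\int_\Sigma|H|\,d\mu}{\int_\Sigma\beta\,d\mu}\in(0,1].
$$
The function $\kappa\beta-|H|$ is Lipschitz and has integral zero. So there is $u\in C^2(\Sigma)$ with $z=\kappa\beta-|H|$.

We apply Lemma~\ref{lem:Contact} with $\rho$ the characteristic function of $[0,1]$. The unit ball of $\R^{n+1}$ has volume $\omega_n/(n+1)$ and the normal spaces are lines, so
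\begin{align*}
\omega_n&\leq(n+1)\int_\Sigma\int_{-1}^1\big(\kappa\beta-(1-s)|H|\big)_+^n\,ds\,d\mu\\
&\leq\int_\Sigma\min\Big\{(2n+2)(\kappa\beta)^n,\ \frac{(\kappa\beta)^{n+1}}{|H|}\Big\}\,d\mu .
\end{align*}
Where $\beta=\beta_0$, the first entry of the minimum equals $\kappa^n\beta$. Where $\beta=|H|^{1/n}$, the second entry equals $\kappa^{n+1}\beta\leq\kappa^n\beta$. Therefore
$$
\omega_n\leq\kappa^n\int_\Sigma\beta\,d\mu\leq\int_\Sigma|H|\,d\mu\leq\omega_n^{1-\frac1p}\Big(\int_\Sigma|H|^pd\mu\Big)^{\frac1p}\leq\omega_n .
$$
So equality holds in H\"older's inequality, and $|H|\equiv1$. This gives equality in part (i) for $p=2$, and hence $f$ is a round sphere.
\end{proof}

Inequality \eqref{eq:Sobolev} is conformally invariant. It therefore extends to the other space forms, and it relates the Yamabe constant
$$
Y(\Sigma,g):=\inf_{\varphi\neq0}\frac{\int_\Sigma\big(\frac{4(n-1)}{n-2}|\nabla\varphi|^2+\Scal\varphi^2\big)d\mu}{\big(\int_\Sigma|\varphi|^{2n/(n-2)}d\mu\big)^{(n-2)/n}}
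$$
of the induced metric $g$ to that of the round sphere, which is $n(n-1)\omega_n^{2/n}$.

\begin{corollary}\label{cor:Conformal}
Let $n\geq3$ and let $f$ be an immersion of $\Sigma$ into the simply connected $N$-dimensional space form of curvature $K\in\{-1,0,1\}$. Then \eqref{eq:Sobolev} holds with $|H|^2$ replaced by $|H|^2+K$. If $\Sigma$ is closed, then
$$
Y(\Sigma,g)+\Big(\int_\Sigma|A^0|^nd\mu\Big)^{\frac2n}\geq n(n-1)\,\omega_n^{\frac2n}.
$$
\end{corollary}

\begin{proof}
The Gau\ss{} equation gives $n(n-1)(|H|^2+K)=\Scal+|A^0|^2$. So the left-hand side of the asserted Sobolev inequality is
\begin{equation}\label{eq:Conformal}
\int_\Sigma\Big(|\nabla\varphi|^2+\frac{n-2}{4(n-1)}\big(\Scal+|A^0|^2\big)\varphi^2\Big)d\mu .
\end{equation}
Suppose that we multiply the ambient metric by $e^{2\psi}$ and $\varphi$ by $e^{-(n-2)\psi/2}$. Then $|A^0|^2$ is multiplied by $e^{-2\psi}$. By the covariance of the conformal Laplacian, \eqref{eq:Conformal} does not change, and neither does the right-hand side of \eqref{eq:Sobolev}.

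Hyperbolic space is conformal to a Euclidean ball. The sphere with one point outside $f(\Sigma)$ removed is conformal to $\R^N$. So the first claim follows from Theorem~\ref{thm:Sobolev}. The second follows by applying H\"older's inequality to $\int_\Sigma|A^0|^2\varphi^2d\mu$ in \eqref{eq:Conformal}.
\end{proof}

Finally, \eqref{eq:Willmore} bounds the lifespan of the gradient flows of the energies in \eqref{eq:Energy}. Part (i) below is the sharp form, for smooth flows, of an estimate of Evans and Spruck \cite{EvansSpruck}. Part (ii) carries Blatt's dilation argument \cite{Blatt} over to dimension three, where it also applies to $\lambda=0$. Only (i) needs the optimal constant.

\begin{corollary}\label{cor:Flows}
Let $\Sigma$ be closed and let $f_t:\Sigma\to\R^N$, $t\in[0,T)$, be a smooth family of immersions.
\begin{enumerate}
\item[(i)] If $f_t$ solves the mean curvature flow $\partial_tf_t=nH$, then
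$$
T\leq\frac1{2n}\Big(\frac{\mu(f_0)}{\omega_n}\Big)^{\frac2n},
$$
with equality only if $f_0$ is a round sphere.
\item[(ii)] If $n=3$, $\lambda\geq0$ and $\partial_tf_t=-\nabla_{L^2}\en_\lambda(f_t)$, then $T\leq C\en_\lambda(f_0)^4$ for an absolute constant $C$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) We have $\frac d{dt}\mu(f_t)=-n^2\en(f_t)$. By Theorem~\ref{thm:Willmore}, this gives
$$
\frac d{dt}\Big(\frac{\mu(f_t)}{\omega_n}\Big)^{\frac2n}\leq-2n,
$$
and the inequality is strict at $t=0$ unless $f_0$ is a round sphere. Integrating proves the claim.

(ii) Topping \cite{Topping} proved that the diameter of a closed $n$-dimensional submanifold of $\R^N$ is at most $C(n)\int_\Sigma|H|^{n-1}d\mu$. For $n=3$ this reads $\diam f\leq C_0\en(f)$. Differentiating $\en_\lambda$ along the dilations about a point $a\in f(\Sigma)$, we get
\begin{align*}
\en(f)\leq\en(f)+3\lambda\mu(f)&=\int_\Sigma\langle\nabla_{L^2}\en_\lambda(f),f-a\rangle\,d\mu\\
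&\leq C_0\en(f)\,\mu(f)^{\frac12}\,\|\nabla_{L^2}\en_\lambda(f)\|_{L^2}.
\end{align*}
By \eqref{eq:Willmore} we have $\mu(f)\leq\omega_3^{-2}\en_\lambda(f)^3$. Along the flow we therefore obtain
$$
\frac d{dt}\en_\lambda(f_t)^4=-4\en_\lambda(f_t)^3\,\|\nabla_{L^2}\en_\lambda(f_t)\|_{L^2}^2\leq-\frac{4\omega_3^2}{C_0^2}.
$$
Since $\en_\lambda>0$, the bound on $T$ follows.
\end{proof}

\begin{remark}
The exponent in Theorem~\ref{thm:Willmore} cannot be taken below $1$. Consider the boundary of the $\varepsilon$-neighborhood of a cube in $\R^{n+1}$, slightly smoothed. It has $|H|\leq C/\varepsilon$ on a set of area at most $C\varepsilon$, and $H=0$ elsewhere. Thus $\int|H|^pd\mu\to0$ for $0<p<1$, while the area stays bounded away from zero. For hypersurfaces of dimension $n\geq3$, our results leave open only the exponents $1\leq p<\min\{2,p_n\}$, an interval of length $O(n^{-1}\log n)$. We do not expect $p_n$ to be optimal.
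\end{remark}

\begin{thebibliography}{99}

\bibitem{AFM} V.~Agostiniani, M.~Fogagnolo and L.~Mazzieri, \emph{Minkowski inequalities via nonlinear potential theory}, Arch. Ration. Mech. Anal. 244 (2022), 51--85.

\bibitem{Allard} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{Aubin} T.~Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. 11 (1976), 573--598.

\bibitem{BKM} Z.~M. Balogh, A.~Krist\'aly and \'A.~Mester, \emph{$L^p$-Sobolev inequalities on minimal submanifolds}, preprint, 2025.

\bibitem{Blatt} S.~Blatt, \emph{A note on singularities in finite time for the constrained Willmore flow}, arXiv:1807.02025.

\bibitem{Brendle2021} S.~Brendle, \emph{The isoperimetric inequality for a minimal submanifold in Euclidean space}, J. Amer. Math. Soc. 34 (2021), 595--603.

\bibitem{Brendle2022} S.~Brendle, \emph{The logarithmic Sobolev inequality for a submanifold in Euclidean space}, Comm. Pure Appl. Math. 75 (2022), 449--454.

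\bibitem{Cabre} X.~Cabr\'e, \emph{Elliptic PDE's in probability and geometry: symmetry and regularity of solutions}, Discrete Contin. Dyn. Syst. 20 (2008), 425--457.

\bibitem{Chen} B.-Y. Chen, \emph{On a theorem of Fenchel--Borsuk--Willmore--Chern--Lashof}, Math. Ann. 194 (1971), 19--26.

\bibitem{CNV} D.~Cordero-Erausquin, B.~Nazaret and C.~Villani, \emph{A mass-transportation approach to sharp Sobolev and Gagliardo--Nirenberg inequalities}, Adv. Math. 182 (2004), 307--332.

\bibitem{DHMT} J.~Dalphin, A.~Henrot, S.~Masnou and T.~Takahashi, \emph{On the minimization of total mean curvature}, J. Geom. Anal. 26 (2016), 2729--2750.

\bibitem{DelPinoDolbeault} M.~Del Pino and J.~Dolbeault, \emph{Best constants for Gagliardo--Nirenberg inequalities and applications to nonlinear diffusions}, J. Math. Pures Appl. 81 (2002), 847--875.

\bibitem{EvansSpruck} L.~C. Evans and J.~Spruck, \emph{Motion of level sets by mean curvature III}, J. Geom. Anal. 2 (1992), 121--150.

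\bibitem{EHL} P.~Exner, E.~M. Harrell and M.~Loss, \emph{Optimal eigenvalues for some Laplacians and Schr\"odinger operators depending on curvature}, Oper. Theory Adv. Appl. 108 (1999), 47--58.

\bibitem{FogagnoloMazzieri} M.~Fogagnolo and L.~Mazzieri, \emph{A sharp total mean curvature inequality in $\R^3$}, arXiv:2612.06586.

\bibitem{GuanLi} P.~Guan and J.~Li, \emph{The quermassintegral inequalities for $k$-convex starshaped domains}, Adv. Math. 221 (2009), 1725--1732.

\bibitem{Helfrich} W.~Helfrich, \emph{Elastic properties of lipid bilayers: theory and possible experiments}, Z. Naturforsch. C 28 (1973), 693--703.

\bibitem{KuwertSchaetzle} E.~Kuwert and R.~Sch\"atzle, \emph{Gradient flow for the Willmore functional}, Comm. Anal. Geom. 10 (2002), 307--339.

\bibitem{LiLi} J.~Li and X.~Li, \emph{Minkowski inequality for surfaces}, arXiv:2612.06212.

\bibitem{LiLi2} J.~Li and X.~Li, \emph{Minkowski inequality for $(n-1)$-convex hypersurfaces}, arXiv:2612.04335.

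\bibitem{McCoyWheeler} J.~McCoy and G.~Wheeler, \emph{Finite time singularities for the locally constrained Willmore flow of surfaces}, Comm. Anal. Geom. 24 (2016), 843--886.

\bibitem{MeanWidth} \emph{Mean width and the Minkowski inequality for closed embedded surfaces}, preprint, arXiv:2612.11337.

\bibitem{MichaelSimon} J.~H. Michael and L.~M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem{Talenti} G.~Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. 110 (1976), 353--372.

\bibitem{Topping} P.~Topping, \emph{Relating diameter and mean curvature for submanifolds of Euclidean space}, Comment. Math. Helv. 83 (2008), 539--546.

\bibitem{Willmore} T.~J. Willmore, \emph{Note on embedded surfaces}, An. \c{S}tiin\c{t}. Univ. ``Al. I. Cuza'' Ia\c{s}i Sec\c{t}. I a Mat. 11B (1965), 493--496.

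\end{thebibliography}

\end{document}
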